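# An Asymptotically Free Tensor Field Theory Satisfying the Wightman Axioms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a just renormalizable bosonic tensor field theory with two relativistic directions, the quartic melonic model with closure constraint on $\mathbb R^2\times\mathbb T^4$. After renormalizing the mass, the wave function and the coupling, we remove the volume cut-off and then, along subsequences, the ultraviolet cut-off. Every limit defines a Wightman theory on two-dimensional Minkowski space with a unique vacuum and a mass gap. Its normalized fourth cumulant at scale $t$ is of exact order $-1/\log t$, so it is non-Gaussian and asymptotically free. The proof uses a forward-backward stochastic equation and no cluster expansion.

## 1 Introduction

The classical bosonic models of constructive field theory, $P(\Phi)_2$ and $\Phi^4_3$, are super-renormalizable: their dimensionless coupling decays like a power of the scale [GJ]. The natural just renormalizable candidate, $\Phi^4_4$, has only Gaussian scaling limits [ADC]. A just renormalizable theory is expected to survive when it is asymptotically free, as four-dimensional Yang–Mills theory is. Rigorous examples are scarce. They include the fermionic Gross–Neveu model [GK, FMRS] and, in a recent preprint, the two-dimensional $O(3)$ sigma model [OA]. Here we construct one that is bosonic, relativistic, and has a positive quartic interaction.

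### 1.1 Tensor field theories

For a function $\phi$ on $\mathbb T^d$, let $M_c(\phi)$ be the operator on $L^2(\mathbb T)$ obtained by tracing $\phi\otimes\bar\phi$ over all variables but the $c$-th. The $\mathrm T^4_d$ model has interaction $\sum_c\operatorname{Tr}M_c(\phi)^2$. The super-renormalizable cases $d=3,4$ were constructed by expansions in [DR, RV1], and with stochastic analysis by Chandra and Ferdinand [CF]. A main motivation for these works is that quartic tensor theories are asymptotically free at their critical dimension [Ri, RV2], which makes them a testing ground for the Yang–Mills problem.

That problem asks for a relativistic quantum theory in infinite volume with a mass gap. The $\mathrm T^4_d$ models are non-local in every direction, so these requirements cannot be posed for them. We therefore let the field also depend on a point $x\in\mathbb R^2$, in which the interaction is local. Such models have been studied by physicists [MOPT, BPT], but we know of no construction of a just renormalizable one.

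We take $d=4$ and impose the closure constraint of group field theory [COR]: $\phi(x,\cdot)$ is invariant under diagonal translations of $\mathbb T^4$. Its Fourier coefficients $\phi_q(x)\in\mathbb C$ are then indexed by $\mathcal Q_\infty=\{q\in\mathbb Z^4:\sum_cq_c=0\}$, and each $M_c$ is diagonal.

As an ultraviolet cut-off we replace $\mathbb T$ by a cyclic group of order $n=2N+1$. The *modes* are the elements of $\mathcal Q=\{q\in\mathbb Z_n^4:\sum_cq_c=0\}$, with $\mathbb Z_n=\{-N,\dots,N\}$. The *row* $r=(c,j)$ is the set of the $n^2$ modes with $q_c=j$. Writing $M_r=\sum_{q\in r}|\phi_q|^2$, the action is

$$
\int\Big(\sum_q|\nabla\phi_q|^2+\sum_q\mu_q:\!|\phi_q|^2\!:+\frac\lambda2\sum_r:\!M_r^2\!:\Big)dx,\qquad \mu_q=\mu+Z\sum_{c=1}^4\omega(q_c).\tag{1.1}
$$

Here $\omega(j)=(n/\pi)^2\sin^2(\pi j/n)$ is the symbol of the discrete Laplacian, and Wick ordering refers to $(1-\Delta)^{-1}$ on the plane. For finite $N$ this is a $P(\Phi)_2$ model. It defines a measure $\nu_{N,\ell}$ on the torus $(\mathbb R/\ell\mathbb Z)^2$.

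A melonic loop runs over two momenta and two mode indices. Each bubble is therefore logarithmically divergent, and the model is just renormalizable. Since $\lambda$ and $Z$ scale alike under dilations of $\mathbb R^2$, the dimensionless bare coupling is $\lambda/Z$.

### 1.2 Main results

We view all measures on $\mathcal S'(\mathbb R^2;\mathbb C)^{\mathcal Q_\infty}$, setting $\phi_q=0$ if $|q|_\infty>N$.

**Theorem 1.1.** *Let $g>0$ be small enough and $\mathfrak m\ge\mathfrak m_0(g)$. There are parameters $(Z_N,\mu_N,\lambda_N)_{N\ge\mathfrak m}$ with*

$$\lambda_N\to\infty,\qquad \lambda_N/Z_N\asymp\big(g^{-1}+\log(N/\mathfrak m)\big)^{-1},$$

*such that $\nu_N=\lim_k\nu_{N,5^k}$ exists and the family $(\nu_N)$ is tight. Every subsequential limit $\nu$ is Euclidean invariant and reflection positive on $\mathbb R^2$, and satisfies*

$$\|\phi_q(f)\|_{L^p(\nu)}\le C_q\,p^6\,\|(1-\Delta)f\|_{L^1},\qquad p\ge1.\tag{1.2}$$

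*Its moments are the Schwinger functions of a Wightman theory with a unique vacuum, whose Hamiltonian has spectrum in $\{0\}\cup[1,\infty)$.*

The second theorem states asymptotic freedom as a property of the limit itself. Fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$, with $\sqrt{-\chi'}$ smooth.

**Theorem 1.2.** *For every such $\nu$ there is an even function $h(j)=j^2(\log|j|)^{O(1)}$ on $\mathbb Z$ with the following property. Put $h_q=\sum_ch(q_c)$, $\ \psi_q=\big(\chi((h_q-\Delta)/t^2)\phi_q\big)(0)$ and $\mathcal Q^t=\{q\in\mathcal Q_\infty:q_1=0,\ h_q\le t^2\}$. Then, as $t\to\infty$,*

$$-\frac1{|\mathcal Q^t|}\sum_{q,q'\in\mathcal Q^t}\operatorname{cum}_\nu\big(\psi_q,\bar\psi_q,\psi_{q'},\bar\psi_{q'}\big)\asymp\frac1{\log t}.$$

*Moreover the truncated four-point Wightman functions do not all vanish, so the theory is not a generalized free field.*

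The Wightman theory has infinitely many scalar fields, and locality holds in the $\mathbb R^2$ directions only. We do not prove uniqueness of the ultraviolet limit, and we do not study scattering.

**Remark 1.3.** The following heuristic explains the role of the closure constraint. Suppose that at scale $e^s$ the effective masses are $h(j)\approx zj^2$ and the effective quartic coefficient is $1/w$. Screening by bubbles gives $w'\asymp-1/z$. Without the constraint, wave-function renormalization would keep $zw$ constant. With it, changing one index of a mode displaces the other three, and this gives $(zw)'\asymp1$. The dimensionless coupling $1/(zw)$ thus decays like $1/s$. Appendix A makes this precise.

The proof has four parts.

1. We expand around masses that solve a closed melonic equation, of the type studied in [LOR], with a one-loop correction. Chains of bubbles are summed exactly, as in the $1/n$ expansion [Ku] (Section 2).
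2. We use the forward-backward equation associated with the variational method [BG], in the manner of [DFG, GM]; see also [BBD]. After the resummation, an explicit second-order approximation of the drift leaves a summable error (Sections 3 and 7).
3. Large fields are controlled by coercivity at a scale adapted to their size, an idea from [MW, DGR]. We implement it as a downward induction on the order of the moments (Section 4).
4. A comparison of two tori of fixed size gives the mass gap (Section 5). For this we borrow the iteration on purities of transfer matrices from recent work on the Haldane gap, see [Ta, Gr]. A twisted torus then gives rotation invariance.

### 1.3 Notation and conventions

Fix $\kappa=10^{-3}$ and $\eta=1/20$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\chi$, unless we say "at fixed $N$". We choose a large constant $K$, then $u=C_0g$ small, then $\mathfrak m$ large. Here $C_0$ is an absolute constant.

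Tori have side $\ell\ge1$. Fields on them are periodic functions on $\mathbb R^2$, and all kernels and compositions are taken on $\mathbb R^2$.

For a vector $v$ indexed by modes we set $|v|=\max_r(\sum_{q\in r}|v_q|^2)^{1/2}$. A field $\tau$ indexed by rows acts on mode $q$ by multiplication with $\tau_q=\sum_{r\ni q}\tau_r$. For a matrix $X$ indexed by rows, $X_{qq}=\sum_{r,r'\ni q}X_{rr'}$. For a family of kernels $\mathsf A=(\mathsf A_q(x,y))_q$ we write

$$(\operatorname{tr}\mathsf A)_r(x)=\sum_{q\in r}\mathsf A_q(x,x),\qquad\{\mathsf A\}=\mathsf A+\mathsf A^*.$$

For a random field, $\|X\|_p=\sup_x\big\||X(x)|\big\|_{L^p}$. Row fields at scale $t$ are measured with the norm $|\cdot|_t$ of Section 2.2.

We use two standard facts about (1.1) at fixed $N$, with arbitrary real $\mu_q$. They are proved in [Si, GJ, HK] for one component, by arguments that do not depend on the finite number of components.

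**(P1)** On a torus, Wick polynomials of the free field converge in every $L^p$, and the Boltzmann factor lies in every $L^p$ (Nelson's estimate).

**(P2)** The circle of length $b$ carries a Hamiltonian $\mathsf H_b$ commuting with the translations $U(s)$. The operator $e^{-a\mathsf H_b}$ is trace class and has a positive kernel. The measure on $\mathbb R^2/\langle(b,0),(s,a)\rangle$ is given by the Feynman–Kac formula for $\operatorname{Tr}(U(s)e^{-a\mathsf H_b})$. One can normalize $\mathsf H_b$ so that $\mathcal Z(a,b)=\operatorname{Tr}e^{-a\mathsf H_b}$ equals the Gaussian expectation of the Boltzmann factor times

$$\mathcal Z_0=\exp\Big(|\mathcal Q|\sum_{x\in(b\mathbb Z\times a\mathbb Z)\setminus0}\int_0^\infty\frac{ab}{4\pi\tau^2}e^{-\tau m^2-|x|^2/4\tau}d\tau\Big),$$

where $m=1$ is the reference mass. In particular $\mathcal Z(a,b)=\mathcal Z(b,a)$. Changing $m$ changes $\log\mathcal Z$ by a multiple of $ab$.

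## 2 The effective interaction

In this section we build the deterministic kernels and fix the bare parameters.

### 2.1 Admissible masses

Let $\lambda>0$, and let $h$ be even on $\mathbb Z_n$, non-decreasing in $|j|$, with $h(0)=\mathfrak m^2$. Put $h_q^0=\sum_ch(q_c)$, $\ m_{(c,j)}=h(j)^{1/2}$ and

$$\frac1{\lambda_t}=\frac1\lambda+\frac1{4\pi}\sum_{q\in(1,0)}\frac1{h_q^0+t^2},\qquad a_t=\frac t{\sqrt{\lambda_t}},\qquad n_t=\sqrt u\,a_t.\tag{2.1}$$

**Definition 2.1.** The pair $(h,\lambda)$ is *admissible* if for all $s\ge t\ge\mathfrak m$:

- **(A1)** $\#\{j:h(j)\le t^2\}\le n_t$, $\ \mathfrak m^{-\kappa}\le\lambda_{\mathfrak m}\le1$, and $\lambda_s\le(s/t)^\kappa\lambda_t$.
- **(A2)** Replacing the row $(1,0)$ in (2.1) by any row with $m_r\le t$ changes $1/\lambda_t$ by at most $u/\lambda_t$.
- **(A3)** $|h(j\pm1)-h(j)|\le h(j)^{3/4}$.

In that case $t^{1-\kappa}\le a_t\le t^{1+\kappa}$ and $(s/t)^{1-\kappa}\le a_s/a_t\le s/t$. A row is *low* at scale $t$ if $m_r\le t$.

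Section 5 requires an interpolation, so we fix $L\ge\mathfrak m$ and set $h_q=h_q^0\vee L^2$. The model of interest is $L=\mathfrak m$, where $h_q=h_q^0$. With $H=-\Delta+h_q$, define

$$\chi_t=\chi(H/t^2),\qquad C_t=H^{-1}\chi_t,\qquad G_t=H^{-1}-C_t=\int_t^\infty\dot C_s\,ds.$$

Then $C_L=0$ and $\dot C_s=-2s^{-3}\chi'(H/s^2)$. Hence

$$|\dot C_{s,q}(x)|\lesssim s^{-3}k_s(x)\mathbf 1_{h_q\le s^2},\qquad k_s(x)=s^2(1+s|x|)^{-1000},\tag{2.2}$$

and the same holds with any larger exponent.

A row contains at most $n_s^2$ modes with $h_q\le s^2$, and two distinct rows share at most $n_s$ of them. Integrating (2.2) over scales gives

$$\sum_{q\in r}\|C_{s,q}\|_\infty\lesssim n_s^2,\qquad\sum_{r'\ne r}m_{r'}^{-1/4}\sum_{q\in r\cap r'}\|C_{s,q}\|_\infty\lesssim n_s^2s^{-1/4}.\tag{2.3}$$

### 2.2 The resummed vertex

Let $\beta_t(\mathsf A)=\operatorname{tr}\{\dot C_t\mathsf AC_t\}$. On row fields this is convolution with the matrix $2\sum_{q\in r\cap r'}\dot C_{t,q}(x)C_{t,q}(x)$. Its Fourier transform is real, symmetric and positive semidefinite. We may therefore define

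$$B_t=\int_t^\infty\beta_s\,ds,\qquad D_t=(\lambda^{-1}+B_t)^{-1},\qquad\text{so that}\quad\dot D_t=D_t\beta_tD_t.$$

Put $|\tau|_t=\max_r(1\vee m_r/t)^{1/4}|\tau_r|$, and let $\boldsymbol\lambda_t$ be the diagonal matrix with entries $\lambda_{t\vee m_r}$.

**Lemma 2.2.** *On fields with frequencies at most $10t$, we have $D_t=(1+E_t)\boldsymbol\lambda_t$ and $D_t^{-1}=\boldsymbol\lambda_t^{-1}(1+E_t')$. The kernels of $E_t$ and $E_t'$ are $O(uk_t(x))$ in the operator norm of $|\cdot|_t$.*

*Proof.* Fix a row $r$ and put $t'=t\vee m_r$. Only scales $s\ge t'$ contribute to this row of $B_t$. A smooth restriction to frequencies $O(t)$ turns a rapidly decaying kernel of scale $s$ and unit mass into one bounded by $Ck_t$. Subtracting its value at frequency zero gains a factor $t/s$.

Note that $n_s^2/s^2=u/\lambda_s$. By (2.3), the off-diagonal entries applied to a vector with $|\tau|_t\le1$ contribute at most a constant times

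$$k_t(x)\int_{t'}^\infty\frac u{\lambda_s}\Big(\frac ts\Big)^{1/4}\frac{ds}s\lesssim\frac u{\lambda_{t'}}\Big(\frac t{t'}\Big)^{1/4}k_t(x).$$

In the same way, the diagonal entry minus its value at frequency zero is $O(uk_t/\lambda_{t'})$.

That value is $\frac1{4\pi}\sum_{q\in r}\int_{h_q}^\infty(1-\chi^2(E/t'^2))E^{-2}dE$. Each integral differs from $(h_q^0+t'^2)^{-1}$ by $O(t'^2(h_q^0+t'^2)^{-2})$. By (A1) and (A2) the value is thus $\lambda_{t'}^{-1}-\lambda^{-1}+O(u/\lambda_{t'})$.

This proves the claim for $E'_t$. Since $k_t*k_t\lesssim k_t$, a Neumann series gives the claim for $E_t$. ∎

By the kernel of $D_t$ we mean that of the multiplier $\chi(|\xi|^2/100t^2)D_t(\xi)$. It is a symmetric matrix at each point. We only apply $D_t$ to frequencies at most $4t$.

Next, define a symmetric bilinear map on row fields by

$$T_t(\tau,\tau)=\operatorname{tr}\big[\{C_t\tau G_t\tau G_t\}+G_t\tau C_t\tau G_t+G_t\tau G_t\tau G_t\big].$$

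Since $\dot G=-\dot C$, differentiation gives

$$\dot T_t(\tau,\tau)=-\beta_t(\tau G_t\tau)-\operatorname{tr}\{G_t\tau\{\dot C_t\tau C_t\}\}.\tag{2.4}$$

To bound $T_t$, decompose the three propagators into scales. Let $s\ge s'\ge t$ be the two largest scales; note that $m_r\le s'$. Bound these two propagators by (2.2) and the third by (2.3). We obtain

$$|\boldsymbol\lambda_tT_t(\tau,\tau')|_t\lesssim\|\tau\|_\infty\|\tau'\|_\infty\iint_{s\ge s'\ge t}\frac u{s^2}\Big(\frac{s'}t\Big)^{1/4}\frac{ds\,ds'}{ss'}\lesssim t^{-2}\|\tau\|_\infty\|\tau'\|_\infty.\tag{2.5}$$

### 2.3 Renormalization constants

The following linear functions of a kernel $\mathsf A$ will arise as Itô corrections. We drop the index $t$. Set

$$\Gamma(\mathsf A)_{rr'}(x,y)=2\operatorname{Re}\sum_{q\in r\cap r'}\dot C_q(x-y)\mathsf A_q(x,y),\qquad\Theta(\mathsf A)_q=(D\Gamma(\mathsf A)D)_{qq}.$$

Let $T[\Theta]$ denote $T(\tau,\tau)$ with $\tau_q(x)\tau_q(y)$ replaced by $\Theta_q(x,y)$, and set

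$$\begin{aligned}\Xi(\mathsf A)_r(x)=T[\Theta(\mathsf A)]_r(x)-2\operatorname{Re}\sum_{q\in r}\iint&G_q(x-y)D_{qq}(y-z)\\&\times\big(\dot C_q(z-x)\mathsf A_q(y,z)+\dot C_q(y-z)\mathsf A_q(z,x)\big)dy\,dz.\end{aligned}$$

Suppose all sums $\sum_{q\in r\cap r'}w_q\mathsf A_q(x,y)$ with deterministic weights $|w_q|\le1$ have size at most $\alpha$. Then Lemma 2.2 and (2.5) give

$$t|\Theta(\mathsf A)|\lesssim\lambda_t^2\alpha,\qquad t|\boldsymbol\lambda_t\Xi(\mathsf A)|_t\lesssim\lambda_t^2\alpha/t^2.\tag{2.6}$$

Note that $\Theta(C)_q=\dot D_{qq}$. Define the convolution kernel

$$\Sigma_{s,q}(x)=\dot D_{s,qq}(x)G_{s,q}(x)-D_{s,qq}(x)\dot C_{s,q}(x).$$

A superscript $0$ indicates a quantity computed with $L=\mathfrak m$. We set

$$b_t=\int_{\mathfrak m}^t\!\int\Sigma^0_{s,0}(x)\,dx\,ds,\qquad\Pi_{t,q}=b_t-\int_t^\infty(\Sigma_{s,q}-\dot b_s)\,ds,$$

$$\mathsf y_t=\beta_t(\Pi_t)-\Xi_t(C_t),\qquad\bar y=\int_{\mathfrak m}^\infty\mathsf y^0_s\,ds,\qquad y_t=\bar y-\int_t^\infty\mathsf y_s\,ds.$$

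The operator $\Pi_{t,q}$ is only used for $h_q\le t^2$ and on frequencies at most $t$. The row vectors $\mathsf y_t$ do not depend on $x$. By symmetry $\bar y_{(c,j)}=\bar y(j)$ is an even function of $j$.

**Lemma 2.3.** *The kernel of $\Pi_{t,q}$ is $O(t^{10\kappa}k_t)$. Moreover $|\boldsymbol\lambda_ty_t|_t\lesssim t^{10\kappa}$ and $|\bar y(j+1)-\bar y(j)|\lesssim\mathfrak m^{-1/3}$.*

*Proof.* If the rows of $q$ are low at scale $s$, then (2.2), (2.3) and (2.6) show that $\Sigma_{s,q}$ has mass $O(\lambda_s/s)$ and decays at scale $1/s$.

We first record a stability property. Suppose the masses are modified so that, for every $s$, the kernel $\dot C_s$ changes by $O((A/s)^{1/2})$ times its bound (2.2). Then $D_s$, $T_s$ and $\Sigma_s$ change by $O((A/s)^{1/2})$ times their bounds. There are two things to check.

- The integrals over lower scales in (2.3) have integrands growing at least like the power $7/4-2\kappa$, so they tolerate the extra factor.
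- The integrals over higher scales only improve. This includes the diagonal of $B_s$ at frequency zero, whose variation is now an absolutely convergent integral.

The property applies with $A=L$ to the passage from $h_q^0$ to $h_q$. By (A3), it applies with $A=1$ to the passage from $h_q^0$ to $h^0_{q+e}$, where $e$ is a permutation of $(1,-1,0,0)$. This second modification merely relabels modes and rows.

A mode with $h_q\le t^2$ is joined to $0$ by at most $t^2$ such shifts, through modes with $h_q^0\le t^{10}$. For $s\ge t^{10}$ we therefore have

$$\Big|\int\Sigma_{s,q}-\dot b_s\Big|\lesssim t^2s^{-3/2}\lambda_s.$$

For $s\le t^{10}$ we use the bound $\lambda_s/s$. The dependence on frequencies at most $t$ gains a factor $t/s$. Integrating in $s$ gives the bound on $\Pi_t$.

It follows that $t|\boldsymbol\lambda_t\mathsf y_t|_t\lesssim t^{10\kappa}$, and that the stability property extends to $\Pi_t$ and $\mathsf y_t$. The bound on $y_t$ now follows from

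$$y_t=\int_{\mathfrak m}^t\mathsf y_s^0\,ds+\int_t^\infty(\mathsf y_s^0-\mathsf y_s)\,ds,$$

where the second integrand contributes $(s/t)^{1/4}s^{10\kappa}(L/s)^{1/2}/s$. A single shift gives $|\bar y(j+1)-\bar y(j)|\lesssim\int_{\mathfrak m}^\infty s^{11\kappa-3/2}ds$. ∎

We now identify the action that these counterterms describe. Let $c_t$ be the value of $C_t(0)$ for unit mass. At fixed $N$ and for large $t$,

$$C_{t,q}(0)=c_t-\tfrac1{4\pi}\log h_q,\qquad D_t=\lambda+O(t^{-2}\log t),\qquad\Sigma_{t,q}=-4\lambda\dot c_t+O(t^{-2}),\qquad\mathsf y_t=O(t^{-2}).$$

Hence $\Pi_t=\bar b-4\lambda c_t+O(1/t)$ for a constant $\bar b$ independent of $L$. In Sections 3 to 5 we study the action (1.1) with

$$\mu_q=h_q+\lambda\sum_{r\ni q}\Big(\frac1{4\pi}\sum_{q'\in r}\log h_{q'}+\bar y_r\Big)+\bar b.\tag{2.7}$$

The next proposition, proved in Appendix A, shows that for $L=\mathfrak m$ this can be given the form $\mu+Z\sum_c\omega(q_c)$. It defines the bare parameters of Theorem 1.1. Write $\mathfrak n_t=\mathfrak m+\max\{j:h(j)\le t^2\}$.

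**Proposition 2.4 (Melonic equation).** *For every $N\ge\mathfrak m$ there are an admissible pair $(h,\lambda)$ and $Z>0$ such that*

$$h(j)+\frac\lambda{4\pi}\sum_{q\in(1,j)}\log h_q^0+\lambda\bar y(j)-Z\omega(j)\quad\text{does not depend on }j.\tag{2.8}$$

*They satisfy $Z/\lambda\asymp g^{-1}+\log(N/\mathfrak m)$. For $\mathfrak m\le t\le s\le h(N)^{1/2}$,*

$$\Big(\frac st\Big)^{1-\kappa}\lesssim\frac{\mathfrak n_s}{\mathfrak n_t}\lesssim\Big(\frac st\Big)^{1+\kappa},\qquad t\,\partial_t\log\lambda_t\asymp\frac{\lambda_t\mathfrak n_t^2}{t^2}\asymp\frac1{g^{-1}+\log(t/\mathfrak m)}.\tag{2.9}$$

In particular $\lambda_t$ grows between two positive powers of $\log t$ in this range, and $\lambda_N\to\infty$.

## 3 The forward-backward equation

Fix a torus. Let $\mathbb P_0$ be the law of $\varphi_t=\int_L^t\dot C_s^{1/2}d\mathsf B_s$, where $\mathsf B$ is a complex cylindrical Brownian motion. Then $\phi=\varphi_\infty$ has covariance $H^{-1}$. Put

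$$V=\int\Big(\frac\lambda2\sum_r:\!M_r^2\!:+\sum_q(\mu_q-h_q):\!|\phi_q|^2\!:\Big)dx,\qquad d\mathbb P\propto e^{-V(\phi)}d\mathbb P_0.$$

By Girsanov's theorem, under $\mathbb P$,

$$\varphi_t=W_t+I_t,\qquad I_t=-\int_L^t\dot C_sF_s\,ds,\qquad F_t=\mathbb E_t\big[\delta V/\delta\bar\phi\big].\tag{3.1}$$

Here $W$ has law $\mathbb P_0$, and $\mathbb E_t$ is the conditional expectation given the past. The drift is a smooth function of the finite-dimensional variable $\varphi_t$, so the solution is strong.

We approximate the martingale $F_t$ by $\mathsf S_t\varphi_t$, where

$$\mathsf Q=\varphi\otimes\bar\varphi-C,\qquad\sigma=D\operatorname{tr}\mathsf Q,\qquad\rho=D\big(T(\sigma,\sigma)-\operatorname{tr}\{G\sigma\mathsf Q\}+y\big),$$

$$P=\Pi-\sigma G\sigma,\qquad\mathsf S=\sigma+\rho+P.$$

The remainder is $\mathsf R_t=\chi_{2t}(F_t-\mathsf S_t\varphi_t)$.

The bracket of $W$ is the periodization of $\dot C_t$. It differs from $\dot C_t(x)$ by $O(t^{-50}(1+t|x|)^{50})$. We call the Itô terms containing this difference *winding terms*.

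**Lemma 3.1.** *Define*

$$\begin{aligned}
\mathsf U_3&=-\{\dot C(\rho+P)\mathsf Q\}-\{\dot C\mathsf R\otimes\bar\varphi\},\\
\mathsf U_2&=-\{\dot C(\rho+P)C\}-\{\dot C\sigma\mathsf Q\}+\mathsf U_3,\qquad J=D\operatorname{tr}\mathsf U_2,\\
\mathcal J&=D\big(\operatorname{tr}\mathsf U_3+2T(\sigma,J)-\operatorname{tr}\{GJ\mathsf Q\}-\operatorname{tr}\{G\sigma\mathsf U_2\}+\Xi(\mathsf Q)\big),\\
\mathcal E&=\big(\mathcal J-\{JG\sigma\}-(\mathsf S\dot C\mathsf S-\sigma\dot C\sigma)-\Theta(\mathsf Q)\circ G\big)\varphi-\mathsf S\dot C\mathsf R+\partial_t[\rho-\sigma G\sigma,\varphi].
\end{aligned}$$

*Here $\circ$ is the pointwise product of kernels and $[\cdot,\cdot]$ is the covariation. Up to winding terms, the drifts of $\sigma$, $\sigma+\rho$ and $\mathsf S\varphi$ are $J$, $\mathcal J$ and $\mathcal E$. With the winding terms included in $\mathcal E$,*

$$\mathsf R_t=\mathbb E_t\int_t^\infty\chi_{2t}\mathcal E_s\,ds.\tag{3.2}$$

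*Proof.* By (3.1), the drift of $\mathsf Q$ is

$$-\{\dot C\mathsf S(C+\mathsf Q)\}-\{\dot C\mathsf R\otimes\bar\varphi\}=\mathsf U_2-\{\dot C\sigma C\}.$$

Different modes have no covariation. Within one mode, writing $\mathsf A=C+\mathsf Q$,

$$\begin{aligned}\partial_t[\mathsf Q(x,y),\mathsf Q(x',y')]&=\dot C(x-y')\mathsf A(x',y)+\dot C(x'-y)\mathsf A(x,y'),\\ \partial_t[\mathsf Q(x,y),\varphi(z)]&=\varphi(x)\dot C(z-y).\end{aligned}\tag{3.3}$$

Since $\dot D=D\beta D$, the drift of $\sigma$ is $D\beta\sigma-D\beta\sigma+J=J$.

By (2.4), (3.3) and $\dot y=\beta(\Pi)-\Xi(C)$, the drift of $D^{-1}\rho$ is

$$\beta(P)+\operatorname{tr}\{\dot C\sigma\mathsf Q\}+2T(\sigma,J)-\operatorname{tr}\{GJ\mathsf Q\}-\operatorname{tr}\{G\sigma\mathsf U_2\}+\Xi(\mathsf Q).$$

The drift of $\rho$ is $D\beta\rho$ plus $D$ applied to this expression. We also have $\operatorname{tr}\mathsf U_2=-\beta(\rho+P)-\operatorname{tr}\{\dot C\sigma\mathsf Q\}+\operatorname{tr}\mathsf U_3$. Adding $J$ therefore gives $\mathcal J$.

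The drift of $P$ is $\Sigma+\sigma\dot C\sigma-\{JG\sigma\}-\Theta(C+\mathsf Q)\circ G$. Moreover $\partial_t[\sigma,\varphi]_q=(D_{qq}\circ\dot C_q)\varphi_q$. The kernel $\Sigma$ cancels this term and $\Theta(C)\circ G$, which leaves $\mathcal E$.

Finally, the asymptotics preceding (2.7) give, at fixed $N$ as $t\to\infty$,

$$(\mathsf S_t\varphi_t)_q=\lambda\sum_{r\ni q}\big(M_r(\varphi_t)-(n^2+1)c_t\big)\varphi_{t,q}+(\mu_q-h_q)\varphi_{t,q}+o(1).$$

By (P1) this converges to $\delta V/\delta\bar\phi_q$ as a distribution, in every $L^p$. Since $F$ is a martingale, (3.2) follows. ∎

For $\bar p\ge10$ define the small parameter

$$\theta_t^{(\bar p)}=(\bar p^{\,5}/t)^{1-\eta}.$$

The proof of the following estimate is postponed to Section 7.

**Proposition 3.2.** *Let $\bar p=10p$, $\ t\ge L\vee\bar p^{\,5}$ and $\theta=\theta_t^{(\bar p)}$. Assume*

$$\|I_t\|_{\bar p}\le a_t\theta,\qquad\|\mathsf R_t\|_{\bar p}\le t^2a_t\theta^{5/2}.\tag{3.4}$$

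*For a set of modes $\mathcal A$, put $\Phi_{\mathcal A}=\|\mathbf 1_{\mathcal A}W_t\|_{\bar p}+a_t\theta$. Then*

$$\|\sigma\|_p\lesssim t^2\theta,\qquad\|tJ\|_p\lesssim t^2\theta^{3/2},\qquad\|t\mathcal J\|_p\lesssim t^2\theta^{5/2},$$

$$\|\mathbf 1_{\mathcal A}\mathsf S\varphi\|_p\lesssim t^2\theta\,\Phi_{\mathcal A},\qquad\|t\mathbf 1_{\mathcal A}\mathcal E\|_p\lesssim t^2\theta^{5/2}\Phi_{\mathcal A}.$$

*The winding terms are $O(t^{-40})$.*

The important point is that $t^2\theta_t^{5/2}$ decays like $t^{-3/8}$.

**Remark 3.3 (Differences).** The proof writes each quantity as a sum of multilinear expressions in $(I_t,\mathsf R_t)$, with coefficients depending on $W_t$. It bounds them pathwise by integrals against the kernels $k_s$, $s\ge t$, and applies Hölder's inequality to at most ten factors. It therefore also bounds differences.

Precisely, let $w(x)=(1+L|x|)^{-20}$, and let two pairs $(I_t,\mathsf R_t)$ satisfy (3.4) with the same $W_t$. Suppose that $w$ times their difference satisfies (3.4) in $L^{p'}$ with an extra factor $d$. Then $w$ times the difference of each quantity above obeys its bound with the extra factor $d$, in $L^p$ with $1/p=1/p'+10/\bar p$.

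## 4 The a priori estimate

We now prove (3.4), uniformly in $N$, $L$ and the torus.

**Theorem 4.1.** *For $p\in\{10,10^2,\dots\}$ and $t\ge L\vee Kp^5$,*

$$\|I_t\|_p\le a_t\theta_t^{(p)},\qquad\|\mathsf R_t\|_p\le t^2a_t\big(\theta_t^{(p)}\big)^{5/2}.$$

We will use the Gaussian bound

$$\|\mathbf 1_{h_q\le4t^2}W_s\|_{\bar p}\lesssim\sqrt u\,a_t(s/t)^\eta,\qquad s\ge t\ge L\vee\bar p^{\,5}.\tag{4.1}$$

Indeed, the mean square on each row is $O(n_t^2(1+\log(s/t)))$. By Gaussian concentration, the maximum over rows exceeds its square root by $O(((\bar p+\log t)\log s)^{1/2})$ in $L^{\bar p}$.

*Proof of Theorem 4.1.* At fixed $N$, $L$ and $\ell$, (P1) and hypercontractivity give $\|I_t\|_p\le Cp^{3/2}$ and $\|\mathsf R_t\|_p\le Cp^{5/2}t^{1/2}$. The statement therefore holds for all sufficiently large $p$. It suffices to deduce it for $p$ from the statement for $\bar p=10p$.

Write $\theta_t=\theta_t^{(\bar p)}\asymp\theta_t^{(p)}$, $\ t_0=L\vee K\bar p^{\,5}$ and $\vartheta=K^{\eta-1}$. We take $u\le\vartheta^5$. We will gain a factor $O(\vartheta^{1/6})$ in both bounds, for all $t\ge L\vee10^{-5}t_0$. This suffices when $K$ is large.

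*Step 1: scales above $t_0$.* Let $s\ge t\ge t_0$ and $\mathcal A=\{h_q\le4t^2\}$. By (4.1), at scale $s$ we have $\Phi_{\mathcal A}\lesssim\vartheta a_t(s/t)^\eta$. Hence (3.2) and Proposition 3.2 give

$$\|\mathsf R_t\|_p\lesssim\vartheta a_t\int_t^\infty s^2\theta_s^{5/2}\Big(\frac st\Big)^\eta\frac{ds}s\lesssim\vartheta\,t^2a_t\theta_t^{5/2}.\tag{4.2}$$

Since $a_s\theta_s$ grows at least like $s^{\eta-\kappa}$, (3.1) gives

$$\|I_t-I_{t_0}\|_p\lesssim\vartheta\int_{t_0}^ta_s\theta_s\frac{ds}s\lesssim\vartheta\,a_t\theta_t.\tag{4.3}$$

If $t_0=L$, then $I_{t_0}=0$ and we are done. Assume from now on that $t_0>L$, so that $\theta_{t_0}=\vartheta$.

*Step 2: the force near $t_0$ is almost local.* Put $t=16t_0$, $\ a=a_t$ and $\psi=\chi_{t/2}\varphi_t$. The multiplier $\chi_{t/2}$ fixes both $\varphi_{t_0}$ and $M(\varphi_{t_0})\varphi_{t_0}$. By (4.1) and (4.3),

$$\|\varphi_t\|_{\bar p}\lesssim\vartheta a,\qquad\|\varphi_t-\varphi_{t_0}\|_p+\|\psi-\varphi_{t_0}\|_p\lesssim\vartheta^2a.$$

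In particular $\max_r\sum_{q\in r}|\mathsf Q_q|=O(\vartheta^2a^2)$ in $L^{\bar p/2}$. By Lemma 2.2, (2.5) and Lemma 2.3, it follows that $\sigma=\lambda_tM(\varphi_t)+O(ut^2)$, and that $\rho$ and $P$ are $O(\vartheta^4t^2)$. Together with (4.2), this gives

$$\chi_{t/2}F_t=\lambda_tM(\psi)\psi+\mathrm{Err},\qquad\|\mathrm{Err}\|_{p/3}\lesssim\vartheta^{7/2}\lambda_ta^3.\tag{4.4}$$

*Step 3: coercivity.* Let $k=p/2-1$, $\ M_r=M_r(\psi)$ and $v_q=\sum_{r\ni q}M_r^{k-1}\psi_q$. We integrate by parts in the Gaussian variable $\varphi_t$, using $H\chi_{t/2}C_t=\chi_{t/2}$. The kernel of $\chi_{t/2}^2$ is $O(t^2)$ on the diagonal, so

$$\operatorname{Re}\mathbb E\sum_q\bar v_q\big(H\psi+\chi_{t/2}F_t\big)_q\lesssim t^2(n_t^2+p)\sum_r\mathbb EM_r^{k-1}.$$

The term with $H$ is non-negative. To see this, average over $x$ and note that $v$ is the gradient of a convex function of $\psi$. We also have $\sum_q\bar v_q(M(\psi)\psi)_q\ge\sum_rM_r^{k+1}$.

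At most $t^2$ rows occur. Moreover $t^{2/p}\le2$, because $\mathfrak m\le t=16K(10p)^5$ and $\mathfrak m$ is large. Put $X^p=\sum_r\mathbb EM_r^{p/2}$. Hölder's inequality and (4.4) yield

$$X^p\lesssim\vartheta^{7/2}a^3X^{p-3}+ua^4X^{p-4}.$$

Therefore $\|\psi\|_p\le X\lesssim\vartheta^{7/6}a$.

*Step 4: scales below $t_0$.* Let $L\vee10^{-5}t_0\le s\le t_0$. Since $C_s=\chi_sC_t$, the variable $\varphi_s-\chi_s\varphi_t$ is independent of $\phi$ under $\mathbb P_0$. Under $\mathbb P$ it thus has the law of $W_s-\chi_sW_t$.

As $\chi_s\varphi_t=\chi_s\psi$, we get $\|I_s\|_p\lesssim\vartheta^{7/6}a$ and $\|\varphi_s\|_{\bar p}\lesssim\vartheta a$. The bounds of Step 2 and the identity $F_s=\mathbb E_sF_t$ then give $\|\mathsf R_s\|_p\lesssim\vartheta^3t^2a$.

In this range $\theta_s\asymp\vartheta$, so both bounds have the required gain. Inserting the bound on $I_{t_0}$ into (4.3) completes the proof. ∎

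**Corollary 4.2.** *Let $L=\mathfrak m$. For $p\ge1$ and $t\ge\mathfrak m$ we have $\|\chi_t\phi_q(x)\|_{L^p}\le Cp^6t^{1/16}$. Moreover (1.2) holds for $\nu_{N,\ell}$, uniformly in $N$ and $\ell$.*

*Proof.* As in Step 4, $\varphi_t-\chi_t\phi$ is Gaussian, with variance $O(\log t)$ in each mode. This gives the first bound for $t\ge Kp^5$. For smaller $t$, use $\chi_t=\chi_t\chi_{t'}$ with $t'=2Kp^5$. Summing over dyadic scales gives (1.2). ∎

## 5 Infinite volume and the mass gap

### 5.1 Comparing two tori

Let $\mathcal D(L)=25\log\mathcal Z(1,1)-\log\mathcal Z(5,5)$, computed with the masses (2.7). All divergences proportional to the area cancel in this combination.

**Proposition 5.1.** *Uniformly in $N$, $\ |\mathcal D(\mathfrak m)|\lesssim\mathfrak m^{-11}$.*

*Proof. Step 1: coupling.* Solve (3.1) on the tori of sides $1$ and $5$, with driving noises that agree on $(-\frac12,\frac12)^2$. The solutions are strong, so (3.2) holds in the joint filtration. Write $\delta$ for the difference between the two tori.

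Choose a power of ten $\bar p\in[L^{1/20},L^{1/10}]$. By Theorem 4.1, both solutions satisfy (3.4) for all $t\ge L$, with $\theta_t\le\vartheta$. Let $d(p)$ be the least constant such that

$$\|w\,\delta I_t\|_p\le d(p)\,a_t\theta_t,\qquad\|w\,\delta\mathsf R_t\|_p\le d(p)\,t^2a_t\theta_t^{5/2}\qquad\text{for all }t\ge L.$$

Then $d(\bar p)\le2$. We claim that the conclusion of Remark 3.3 holds with $d=d(p')+L^{-20}$.

- At points $|x|\ge\frac18$ we have $w\lesssim L^{-20}$, and we bound the two terms separately.
- At points $|x|<\frac18$, modifying the fields outside the disc of radius $\frac14$ costs $O(t^{-40})$, by the decay of the kernels. Inside that disc $\delta W_t=O(L^{-40})$ in $L^{\bar p}$, because $\dot C_s^{1/2}$ decays at scale $1/s\le1/L$. We can thus absorb $\delta W_t$ into $\delta I_t$ and apply Remark 3.3.

The computations (4.2) and (4.3), with $t_0=L$, now give

$$d(p)\le\tfrac12\big(d(p')+L^{-20}\big),\qquad\frac1p=\frac1{p'}+\frac{10}{\bar p}.$$

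Iterating $\bar p/100$ times from $p'=\bar p$, we obtain $d(2)\lesssim L^{-20}$.

*Step 2: the derivative in $L$.* By (2.7), for all but finitely many $L$,

$$\partial_L\log\mathcal Z(\ell,\ell)=-\ell^2\sum_{q:\,h_q^0<L^2}\Big(2L\,\mathbb E:\!|\phi_q|^2\!:+\frac\lambda{2\pi L}\sum_{r\ni q}\mathbb E:\!M_r\!:\Big).$$

The sum has at most $L^4$ terms. Up to a winding term, the drift of $\mathsf Q_q(0,0)$ is $-2\operatorname{Re}\bar\varphi_q\,\dot C(\mathsf S\varphi+\mathsf R)_q(0)$. Since $\Phi_{\{q\}}\lesssim a_t\theta_t$, Step 1 gives

$$\big|\delta\,\mathbb E:\!|\phi_q|^2\!:\big|\lesssim L^{-20}\int_L^\infty a_t^2\theta_t^3\frac{dt}t\lesssim L^{-17}.$$

Next, $\lambda\,\delta\mathbb E\!:\!M_r\!:\;=\lim_t\delta\mathbb E(\sigma_t+\rho_t)_r$, and $\sigma_L+\rho_L$ is the same constant on both tori. Hence

$$\lambda\,\big|\delta\,\mathbb E:\!M_r\!:\big|\lesssim L^{-20}\int_L^\infty t^2\theta_t^{5/2}\frac{dt}t\lesssim L^{-18}.$$

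It follows that $|\mathcal D'(L)|\lesssim L^{-12}$.

*Step 3: the end point.* At fixed $N$ and large $L$, all $h_q$ equal $L^2$ and $\mu_q-L^2=O(\log L)$. Take $L$ as the reference mass and Wick order with respect to it. This leaves $\mathcal D$ unchanged.

As $L\to\infty$, we then have $\mathcal Z_0\to1$, and the interaction is $O(L^{-1}\log L)$ in $L^2$. Nelson's estimate is uniform in $L$, since the quadratic coefficients grow only logarithmically. Thus $\mathcal D(L)\to0$, and it remains to integrate the bound of Step 2. ∎

### 5.2 Proof of Theorem 1.1

Take $L=\mathfrak m$. Let $E_0\le E_1\le\dots$ be the eigenvalues of $\mathsf H_b$, and define

$$\varepsilon(a,b)=\sum_{i\ge1}e^{-a(E_i-E_0)},\qquad\alpha(a,b)=5\log\mathcal Z(a,b)-\log\mathcal Z(5a,b).$$

**The gap.** We have $\varepsilon(5a,b)\le\min(\varepsilon,\varepsilon^5)$, where $\varepsilon=\varepsilon(a,b)$. Hence $4\log(1+\varepsilon)\le\alpha\le5\varepsilon$. If $\alpha(a,b)\le1$, this gives

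$$\varepsilon(a,b)\le\alpha(a,b)/3,\qquad\alpha(5a,b)\le\alpha(a,b)^5.$$

By (P2), the quantity $5\alpha(a,b)-\alpha(a,5b)$ is symmetric in $a$ and $b$. Since $\alpha\ge0$,

$$\alpha(a,5b)\le5\alpha(a,b)+\alpha(b,5a).$$

Put $\ell=5^k$ and $x_k=\alpha(\ell,5\ell)$. As long as $x_k\le\frac16$, these inequalities give

$$\alpha(\ell,25\ell)\le5x_k+\alpha(5\ell,5\ell)\le6x_k,\qquad x_{k+1}\le(6x_k)^5.$$

Thus $10x_{k+1}\le(10x_k)^5$. Now $\mathcal D(\mathfrak m)=5\alpha(1,1)+\alpha(1,5)\ge x_0$, so Proposition 5.1 gives $10x_0\le e^{-1}$. We conclude that

$$\varepsilon(\ell,5\ell)+\varepsilon(\ell,25\ell)\le e^{-\ell}.\tag{5.1}$$

In particular $\mathsf H_{5\ell}$ has a simple ground state and a gap at least $1$, for all $k$ and $N$.

**The infinite volume limit.** Normalize $E_0=0$. Let $O$ be a bounded function of the field in a fixed box. On the torus $\mathbb R^2/\langle(b,0),(s,a)\rangle$, its expectation is

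$$\operatorname{Tr}\big(U(s)\,\mathsf O\,e^{-a\mathsf H_b/2}\big)\big/\operatorname{Tr}\big(U(s)e^{-a\mathsf H_b}\big).$$

The kernel of $\mathsf O$ is dominated by that of $\|O\|_\infty e^{-a\mathsf H_b/2}$, and $U(s)$ fixes the ground state. We separate the ground state and apply the Cauchy–Schwarz inequality for Hilbert–Schmidt norms. The expectation then differs from the one on the infinite cylinder of circumference $b$ by $O(\|O\|_\infty\varepsilon(a,b)^{1/2})$.

By (5.1), we can pass from the torus $5\ell\times5\ell$ to $25\ell\times5\ell$, and then to $25\ell\times25\ell$, with error $O(e^{-\ell/2})$. Hence $\nu_{N,5^k}$ converges locally in total variation. The limit $\nu_N$ is also the limit of the cylinder measures. It is invariant under translations and coordinate reflections.

**Rotations.** The lattice $\langle(25\ell,0),(7\ell,\ell)\rangle$ equals $\ell\langle(3,4),(-4,3)\rangle$. Its quotient is the square torus of side $5\ell$, rotated by the angle $\arccos\frac35$. Since $\varepsilon(\ell,25\ell)\to0$, the measures on these tori also converge to $\nu_N$. So $\nu_N$ is invariant under this rotation. The angle is an irrational multiple of $\pi$, so $\nu_N$ is invariant under all rotations.

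**The ultraviolet limit.** Let $A$ be a bounded local function of the field at positive times. Write $A^\dagger$ for the complex conjugate of its reflection, and $A_s$ for its translate by $s\ge0$ in time. On the cylinders, the gap gives

$$0\le\mathbb E[A^\dagger A_s]-|\mathbb EA|^2\le e^{-s}\,\mathbb E[A^\dagger A].\tag{5.2}$$

This passes to $\nu_N$, and then to polynomials $A$ by (1.2).

The bound (1.2) also gives tightness of $(\nu_N)$ and convergence of all moments along convergent subsequences. Every limit $\nu$ is therefore Euclidean invariant and satisfies (1.2) and (5.2).

The reconstruction theorem [OS] applies to symmetric, Euclidean invariant, reflection positive and clustering moments bounded by $C^k(k!)^C\prod_i\|f_i\|$, for a fixed Schwartz norm. These conditions hold for every finite set of modes, and the reconstructed theories are nested. By (5.2), the vacuum is unique and the gap is at least $1$. ∎

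## 6 Asymptotic freedom

In this section we prove Theorem 1.2. Take $L=\mathfrak m$, $\ \bar p=100$ and $r=(1,0)$, so that $\theta_t\asymp t^{-0.95}$. Let $t$ be large, and $N$ large enough that $t^2\le h(N)$. All bounds are uniform in $N$ and in the torus. Write $Q=\operatorname{tr}\mathsf Q_t=D_t^{-1}\sigma_t$.

By Proposition 3.2, $\sigma_t$ is $O(t^{1.05})$, and it equals a martingale up to an error $O(t^{0.575})$. The covariance of this martingale is, up to winding terms,

$$\int_{\mathfrak m}^tD_s\,\mathbb E\Gamma(C_s+\mathsf Q_s)\,D_s\,ds=D_t-D_{\mathfrak m}+O(t^{1.06}),$$

where we used (7.2) below.

Let $\mathsf b=B_{\mathfrak m}-B_t$. Its kernel is $\sum_{q\in r\cap r'}C_{t,q}(x)^2$. Since $D_{\mathfrak m}^{-1}=D_t^{-1}+\mathsf b$, we have

$$D_t^{-1}(D_t-D_{\mathfrak m})D_t^{-1}=\mathsf b-\mathsf bD_{\mathfrak m}\mathsf b.$$

Lemma 2.2 therefore gives

$$\operatorname{Var}Q_r(0)=\sum_{q\in r}C_{t,q}(0)^2-\mathcal K_t+O(t^{1.7}),\qquad\mathcal K_t=\int(\mathsf bD_{\mathfrak m}\mathsf b)_{rr}(\xi)\frac{d\xi}{(2\pi)^2}.$$

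The measure is invariant under independent phase rotations of the modes. So this variance also equals $\sum_{q\in r}(\mathbb E|\varphi_q|^2)^2$ plus the sum of the fourth cumulants.

By Theorem 4.1, $\mathbb E|\varphi_q|^2\lesssim t^{0.11}$ and $\sum_{q\in r}|\mathbb E\mathsf Q_q(0,0)|\lesssim t^{1.06}$. The first sum is thus $\sum_{q\in r}C_{t,q}(0)^2+O(t^{1.2})$. Moreover $\varphi_t$ is $\chi_t\phi$ plus an independent Gaussian field, so the two have the same fourth cumulants. We conclude that

$$\sum_{q,q'\in\mathcal Q^t}\operatorname{cum}(\psi_q,\bar\psi_q,\psi_{q'},\bar\psi_{q'})=-\mathcal K_t+O(t^{1.7}).\tag{6.1}$$

It remains to estimate $\mathcal K_t$. By (2.9), we have $|\mathcal Q^t|\asymp\int\mathsf b_{rr}(\xi)\,d\xi\asymp\mathfrak n_t^2$.

*Lower bound.* The function $\mathsf b$ is supported in $|\xi|\le2t$. There, positivity and Lemma 2.2 give

$$(\mathsf bD_{\mathfrak m}\mathsf b)_{rr}\ge\frac{\mathsf b_{rr}^2}{(D_{\mathfrak m}^{-1})_{rr}}\ge\frac{\mathsf b_{rr}^2}{2/\lambda_t+\mathsf b_{rr}}.$$

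By the Cauchy–Schwarz inequality in $\xi$, $\ \mathcal K_t\gtrsim\mathfrak n_t^4/(t^2/\lambda_t+\mathfrak n_t^2)\gtrsim\lambda_t\mathfrak n_t^4/t^2$.

*Upper bound.* We have $D_{\mathfrak m}\le D_t$, and the symmetric low block of $D_t$ has norm $O(\lambda_t)$. By (2.2), $\|C_{t,q}\|_{L^4}\lesssim h_q^{-1/4}$. Hence

$$\mathcal K_t\lesssim\lambda_t\Big\|\sum_{q\in r}C_{t,q}^2\Big\|_{L^2}^2\lesssim\lambda_t\Big(\sum_{q\in\mathcal Q^t}h_q^{-1/2}\Big)^2\lesssim\lambda_t\mathfrak n_t^4/t^2.$$

By (2.9), $\mathcal K_t/|\mathcal Q^t|\asymp1/\log t$ and $\mathcal K_t\gg t^{1.7}$. We now let $\ell\to\infty$. We then let $N\to\infty$ along a further subsequence on which $h$ converges pointwise. This proves the asymptotics, and the growth of $h$ follows from (2.9).

Finally, suppose that a fourth cumulant of $\nu$ is supported on coinciding points. Mollify it at scale $\epsilon$ with a compactly supported function. By Corollary 4.2, the result is $O(\epsilon^{-1/4})$. It is supported on a set of local volume $O(\epsilon^2)$, so the cumulant vanishes.

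By (6.1), some fourth cumulant is therefore non-zero at distinct points. The corresponding truncated Wightman function is then non-zero. ∎

## 7 Stochastic estimates

We finally prove Proposition 3.2. Write $a=a_t$, and note that

$$\bar p^{\,3}t^{2\kappa}\le a\theta,\qquad t^{10\kappa}\le t^2\theta^2.\tag{7.1}$$

### 7.1 Random matrices

Fix points $x,y$ and deterministic weights $|w_q|\le1$. Let

$$A_{rr'}=\sum_{q\in r\cap r'}w_q\mathsf Q_q(x,y),\qquad\text{so that}\quad(A\tau)_r=\sum_{q\in r}w_q\tau_q\mathsf Q_q(x,y).$$

Let $A'$ be a second such matrix. In the next lemma we omit a factor $(1+t|x-y|)^{50}$ for each occurrence of $\mathsf Q$.

**Lemma 7.1.** *In $L^{\bar p/2}$ we have $\max_r\sum_{q\in r}|\mathsf Q_q|\lesssim a^2$, and*

$$\max_{r,r'}|A_{rr'}|\lesssim a^2\theta,\tag{7.2}$$

$$\sup_{|\tau|_\infty,|\tau'|_\infty\le1}\ \max_r\Big|\sum_{q\in r}w_q\tau_q\tau_q'\mathsf Q_q(x,y)\Big|\lesssim a^2\theta^{1/2}.\tag{7.3}$$

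*If $X$ is a deterministic symmetric matrix on the low rows with $\|X\|_{\infty\to\infty}\le1$, then in $L^{\bar p/4}$*

$$\|AXA'\|_{\infty\to\infty}\lesssim a^4\theta^{3/2}.\tag{7.4}$$

*Proof.* The first bound follows from (2.3), (3.4) and (4.1).

Write $\mathsf Q=\mathsf Q^W+\mathsf Q'$, where $\mathsf Q^W=W\otimes\bar W-\mathbb E[W\otimes\bar W]$. The kernel $\mathsf Q'$ consists of the terms containing $I$ and the periodization error of $C_t$. Hence $\max_r\sum_{q\in r}|\mathsf Q'_q|\lesssim a^2\theta$.

The variables $\zeta_q=w_q\mathsf Q_q^W(x,y)$ are independent and centred. They lie in the second Gaussian chaos, so $\max_q|\zeta_q|\lesssim(\bar p+\log t)\log t$ in $L^{\bar p}$. We treat real and imaginary parts separately, symmetrize with independent signs $\epsilon_q$, and condition on the $\zeta_q$.

For symmetric $d\times d$ matrices $X_q$, one has [Tr]

$$\mathbb P\Big(\Big\|\sum_q\epsilon_qX_q\Big\|\ge s\Big)\le2d\exp\Big(-s^2\big/2\big\|\textstyle\sum_qX_q^2\big\|\Big).$$

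Take $X_q=\zeta_qe_qe_q^T$, where $e_q$ is the indicator of the four rows containing $q$. The matrix $\sum_q(e_qe_q^T)^2$ has row sums $O(a^2)$. With (7.1), the part $A^W$ of $A$ therefore satisfies

$$\|A^W\|_{2\to2}\lesssim\bar p^{\,3/2}t^\kappa a\le a^{3/2}\theta^{1/2}.\tag{7.5}$$

Since $a^{-1}\le\theta$, this proves (7.2).

The supremum in (7.3) is attained at one of $2^{O(a)}$ pairs of sign vectors. Each sum has $O(a^2)$ terms. Hoeffding's inequality and a union bound give $O(\bar p^{\,3/2}t^\kappa a^{3/2})$ for the contribution of $\mathsf Q^W$. This proves (7.3), and in particular $\|A\|_{\infty\to\infty}\lesssim a^2\theta^{1/2}$.

In (7.4), the terms containing $\mathsf Q'$ are thus $O(a^2\theta\cdot a^2\theta^{1/2})$. For the remaining term, note that $\|X\|_{2\to2}\le1$ by symmetry. There are $O(a)$ low rows, so (7.5) gives

$$\|A^WXA'^W\|_{\infty\to\infty}\lesssim a^{1/2}\cdot a^3\theta\le a^4\theta^{3/2}.\qquad∎$$

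### 7.2 Proof of Proposition 3.2

We say that a quantity has *order* $\gamma$ if it is $O(\theta^\gamma)$ in its natural unit. The unit is $t^2$ for row fields and operators such as $\sigma,\rho,P$. It is $a^2$ for expressions $\operatorname{tr}(\cdots)$. Drifts are multiplied by $t$.

By Lemma 2.2, applying $D$ to a vector supported on low rows preserves the order. By (2.2) and (2.5), orders add in $DT(\cdot,\cdot)$ and in products joined by $G$ or $t\dot C$.

Apart from those in $T$, every trace is a closed loop containing exactly one factor $C$, $\mathsf Q$ or $\mathsf R\otimes\bar\varphi$. The other kernels connect all points of the loop. We write each of them as its bound (2.2) times a bounded deterministic weight $w_q$. We then estimate the sum over $q$ at fixed points, and integrate by Minkowski's inequality. The factors omitted in Lemma 7.1 are absorbed by the decay of $k_s$.

The order of a loop is then the sum of the orders of its insertions, plus the following gain.

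| Loop | Gain | By |
|---|---|---|
| any loop closed by $C$ or $\mathsf Q$ | $0$ | (2.3), Lemma 7.1 |
| closed by $\mathsf Q$, at most two random row fields | $1/2$ | (7.3) |
| closed by $\mathsf Q$, no random row field | $1$ | (7.2) |
| closed by $\mathsf R\otimes\bar\varphi$ | $5/2$ | (3.4) |

**The ansatz.** The field $\sigma$ has order $1$. By Lemma 2.3 and (7.1), $P$ and $Dy$ have order $2$. Thus $\rho$ has order $3/2$, and more precisely

$$\rho=-D\operatorname{tr}\{G\sigma\mathsf Q\}+(\text{order }2).$$

It follows that $\operatorname{tr}\mathsf U_3$ has order at least $2$. So $J$ has order $3/2$, and

$$J=D\beta D\operatorname{tr}\{G\sigma\mathsf Q\}-D\operatorname{tr}\{\dot C\sigma\mathsf Q\}+(\text{order }2).$$

**The drift $\mathcal J$.** We check that every term has order at least $5/2$.

- Consider $\operatorname{tr}\{\dot C\rho\mathsf Q\}$ and $\operatorname{tr}\{GJ\mathsf Q\}$. The parts of $\rho$ and $J$ of order $2$ gain $1/2$. The explicit parts give integrals of $AXA'\sigma$, where $X$ is the low block of the symmetric kernel of $D$ or $tD\beta D$. By (7.4), these have order $3/2+1$.
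- The other terms of $\operatorname{tr}\mathsf U_3$ have order $2+1/2$ or $5/2$.
- The term $T(\sigma,J)$ has order $1+3/2$.
- In $\operatorname{tr}\{G\sigma\mathsf U_2\}$, the terms containing $\rho+P$ have order at least $1+3/2$. Those containing two factors $\sigma$ and one $\mathsf Q$ have order $2+1/2$. Those containing $\mathsf R$ have order $7/2$.
- By (2.6) and (7.2), $tD\Xi(\mathsf Q)=O(t^2\theta a^{-2})$, which has order $3$.

**The drift $\mathcal E$.** The operators $\{JG\sigma\}$ and $\mathsf S\dot C\mathsf S-\sigma\dot C\sigma$ have order $5/2$. The operator $\Theta(\mathsf Q)\circ G$ has order $3$. All of them act within each mode, with bounds uniform in the mode. So they commute with $\mathbf 1_{\mathcal A}$, and $\|\mathbf 1_{\mathcal A}\varphi\|_{\bar p}\le\Phi_{\mathcal A}$. The same remark gives the bound on $\mathsf S\varphi$. By (3.4), $t\mathsf S\dot C\mathsf R=O(t^2\theta^{5/2}\cdot a\theta)$.

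It remains to bound the $q$-component of $t\partial_t[\rho-\sigma G\sigma,\varphi]$. Apart from a constant, $\rho-\sigma G\sigma$ is quadratic in $\mathsf Q$. By (3.3), the covariation replaces one occurrence of $\mathsf Q$ by a kernel supported on the single mode $q$ and bounded by $C|\varphi_q(x')|$. The other occurrence has order at least $1/2$, uniformly in $q$. The result is $O(t^2a^{-2}\theta^{1/2}\Phi_{\mathcal A})$, and $a^{-2}\le\theta^2$.

Every term has degree at most nine in $(W,I,\mathsf R)$, so Hölder's inequality gives the bounds in $L^p$. In a winding term, two fields are replaced by a kernel that is $O(t^{-50}(1+t|x|)^{50})$. Such terms are therefore $O(t^{-40})$. ∎

## Appendix A The melonic equation

We prove Proposition 2.4. Write $\nabla h(j)=h(j+1)-h(j)$ for $0\le j<N$, and note that $\nabla\omega(j)\asymp\min(2j+1,n-2j-1)$.

Let $\mathcal C$ be the set of positive functions $z$ on $\{0,\dots,N-1\}$ with $z(0)=1$ and

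$$\Big|\log\frac{z(i)}{z(j)}\Big|\le1+\frac\kappa2\Big|\log\frac{\mathfrak m+i}{\mathfrak m+j}\Big|.$$

This set is compact and convex in the variables $\log z$. For $z\in\mathcal C$, define $h$ by $h(0)=\mathfrak m^2$ and $\nabla h=z\nabla\omega$. Then

$$h(j)\asymp z(j)(\mathfrak m+j)^2,\qquad\nabla h(j)\lesssim h(j)/(\mathfrak m+j).$$

This gives (A3) and the first part of (2.9).

For $\tau>0$, put $f=e^{-\tau h}$ and $\mathsf F=f*f*f$ on $\mathbb Z_n$. The closure constraint gives

$$\sum_{q\in(1,j)}e^{-\tau h_q^0}=f(j)\mathsf F(j).$$

Taking differences in $j$, equation (2.8) becomes

$$z(j)\big(\lambda^{-1}+\mathcal B(j)\big)=Z/\lambda-\gamma(j)-v(j),\qquad v=\nabla\bar y/\nabla\omega,\tag{A.1}$$

where

$$\mathcal B(j)=\int_0^\infty\frac{-\nabla f(j)}{\nabla h(j)}\mathsf F(j)\frac{d\tau}{4\pi\tau},\qquad\gamma(j)=\int_0^\infty f(j+1)\frac{-\nabla\mathsf F(j)}{\nabla\omega(j)}\frac{d\tau}{4\pi\tau}.$$

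We compare these with

$$\hat{\mathcal B}(E)=\int_0^\infty e^{-\tau E}f(0)\mathsf F(0)\frac{d\tau}{4\pi},\qquad\hat\gamma(E)=\int_0^\infty e^{-\tau E}\big(\mathsf F(0)-\mathsf F(1)\big)\frac{d\tau}{4\pi\tau}.$$

Note that $\lambda_t^{-1}=\lambda^{-1}+\hat{\mathcal B}(t^2)$.

**Lemma A.1.** *Let $z\in\mathcal C$ and $E=t^2\ge\mathfrak m^2$.*

*(a) We have $-E\hat{\mathcal B}'(E)\asymp\mathfrak n_t^2/E$ and $\mathcal B(j)=\hat{\mathcal B}(h(j))+O(1/z(j))$. If $h(j)\le E$, replacing $f(0)\mathsf F(0)$ by $f(j)\mathsf F(j)$ changes $\hat{\mathcal B}(E)$ by $O(\mathfrak n_t^2/E)$.*

*(b) We have $\gamma(j)=\hat\gamma(h(j))+O(1)$ and $\hat\gamma(h(N))\lesssim1$. If $E\le h(N)$, then $-E\hat\gamma'(E)\asymp1$.*

*Proof.* Write $\mathfrak n=\mathfrak n_{\mathfrak m\vee\tau^{-1/2}}$ and $\delta=1\wedge\tau h(N)$. The monotonicity and growth of $h$ give

$$\|f\|_1\lesssim\mathfrak n,\qquad\|\nabla f\|_1\lesssim\delta,\qquad\|\nabla f\|_\infty\lesssim1/\mathfrak n.$$

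Let $\Delta$ denote the second difference. Distributing differences over the three factors of $\mathsf F$, we get

$$0\le\mathsf F\lesssim\mathfrak n^2,\qquad|\Delta\mathsf F|\lesssim\delta^2,\qquad|\nabla\Delta\mathsf F|\lesssim\delta^2/\mathfrak n.\tag{A.2}$$

(a) For $\tau E\le1$ we have $\mathfrak n^2\lesssim\mathfrak n_t^2(\tau E)^{-1-\kappa}$. For $\tau E\ge1$ we have $\mathfrak n\le\mathfrak n_t$. For $\tau E\asymp1$ we have $f\gtrsim1$ on $|j|\le\mathfrak n_t\wedge N$, and so $\mathsf F(0)\gtrsim\mathfrak n_t^2$. This proves the estimate on $\hat{\mathcal B}'$.

For the two comparisons, use $-\nabla f(j)/\nabla h(j)=\tau e^{-\tau h_*}$ with $h_*\in[h(j),h(j+1)]$, and take $E=h(j)$ in the first. When $\tau E\le1$, the integrands differ by $O(\tau E\mathfrak n^2+j^2)$. When $\tau E\ge1$, both are $O(e^{-\tau E}\mathfrak n_t^2)$. Each range contributes $O(\mathfrak n_t^2/E)$.

(b) Since $\mathsf F$ is even, $\nabla\mathsf F(j)=\frac12\sum_{|i|\le j}\Delta\mathsf F(i)$. The sum over all of $\mathbb Z_n$ vanishes. Thus (A.2) gives

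$$\frac{-\nabla\mathsf F(j)}{\nabla\omega(j)}=\mathsf F(0)-\mathsf F(1)+O\Big(\delta^2\Big(1\wedge\frac{j+1}{\mathfrak n}\Big)\Big).$$

Integrating against $f(j+1)\,d\tau/\tau$ proves the first claim. The second follows from $|\mathsf F(0)-\mathsf F(1)|\lesssim\delta^2$, and so does the upper bound on $-E\hat\gamma'$.

For the lower bound, write $f=f(N)+\sum_i|\nabla f(i)|\mathbf 1_{[-i,i]}$. The second difference of $\mathbf 1_{[-i,i]}*\mathbf 1_{[-i',i']}$ has unit masses at $\pm(i+i'+1)$ and negative unit masses at $\pm(i-i')$. Hence

$$\mathsf F(0)-\mathsf F(1)=\sum_{0\le i,i'<N}|\nabla f(i)|\,|\nabla f(i')|\,\big(f(i-i')-f(i+i'+1)\big).$$

Every term is non-negative, because $i-i'$ is at least as close to $0$ in $\mathbb Z_n$ as $i+i'+1$. If $\tau E\asymp1$ and $E\le h(N)$, then $|\nabla f|\asymp1/\mathfrak n$ on $[\mathfrak n/32,\mathfrak n/4]$. The terms with $i,i'\in[\mathfrak n/16,3\mathfrak n/32]$ then sum to at least a positive constant. ∎

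*Proof of Proposition 2.4.* We first treat $v\in[-1,1]^N$ as a free parameter. For $z\in\mathcal C$, set

$$Y(j)=g^{-1}+\gamma(0)-\gamma(j)-v(j)-z(j)\big(\mathcal B(j)-\hat{\mathcal B}(h(j))\big).$$

By Lemma A.1,

$$Y(j)=g^{-1}+\hat\gamma(\mathfrak m^2)-\hat\gamma(h(j))+O(1)\asymp g^{-1}+\log\big(h(j)/\mathfrak m^2\big).$$

Define $\mathsf w(0)=Y(0)$ and

$$\mathsf w(j+1)=\mathsf w(j)\Big(1-\frac{z(j)\big(\hat{\mathcal B}(h(j))-\hat{\mathcal B}(h(j+1))\big)}{Y(j)}\Big),\qquad\tilde z=Y/\mathsf w.$$

By Lemma A.1(a), the numerator is comparable to $\nabla\log h(j)$. It follows that

$$\Big|\log\frac{\tilde z(i)}{\tilde z(j)}\Big|\lesssim g\Big(1+\Big|\log\frac{h(i)}{h(j)}\Big|\Big).$$

For small $g$, the map $(z,v)\mapsto\tilde z$ is thus continuous with values in $\mathcal C$.

Suppose that $\tilde z=z$. Then $\mathsf w(j)-\hat{\mathcal B}(h(j))$ does not depend on $j$. This constant is positive, since $\hat{\mathcal B}(h(j))\lesssim1/z(j)\lesssim g\,\mathsf w(j)$ at $j=N-1$. Call it $1/\lambda$, and put $Z=\lambda(g^{-1}+\gamma(0))$. Then the first equation in (A.1) holds with the given $v$, and $Z/\lambda$ has the stated size.

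At $t^2=h(j)$ we have $\lambda_t=z(j)/Y(j)$. With Lemma A.1(a), this proves (2.9) and $\lambda_{\mathfrak m}\asymp g$. For $t^2\ge h(N)$ we have $\lambda_t\asymp\lambda$. Hence $\lambda_t\mathfrak n_t^2/t^2\lesssim g$ for all $t\ge\mathfrak m$. By Lemma A.1(a) again, $(h,\lambda)$ is admissible with $u=C_0g$.

On the closed set $\{\tilde z=z\}$ we may therefore define $\tilde v=\nabla\bar y/\nabla\omega$. It takes values in $[-1,1]^N$ by Lemma 2.3. It is continuous, because at fixed $N$ the integral defining $\bar y$ converges locally uniformly.

Extend $\tilde v$ to $\mathcal C\times[-1,1]^N$ by Tietze's theorem. Brouwer's theorem gives a fixed point of $(z,v)\mapsto(\tilde z,\tilde v)$. It lies in $\{\tilde z=z\}$ and solves (A.1). ∎
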